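# A quadratic degree bound for invariants of binary forms, and a Noether-type bound for reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the null cone of binary forms of degree $d$ is defined by invariants of degree $O(d)$, which is optimal. We deduce that the invariants and covariants of a binary $d$-ic, and the combinants of a pencil of $d$-ics, have generators and relations of degree $O(d^2)$. The previous bound for generators of the covariants was Jordan's $d^6$ (1876–79). The deduction uses a new inequality for all reductive groups, which replaces Derksen's quadratic dependence on the null cone degree by a linear one. Finally, for a connected reductive group $G$ and a representation with weights of length at most $d$, we show that the invariants are generated in degree $O((d\log d)^{\dim G})$, whatever the dimension of the representation.

## 1. Introduction

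We work over $\mathbb C$. Let $V$ be a representation of a reductive group $G$. Put $A=\mathbb C[V]^G$, let $A_+$ be its ideal of positive degree, and let $s$ be its Krull dimension. We assume $s\ge1$. The *null cone* is the zero set of $A_+$ in $V$. Define:

- $\beta(G,V)$, the least $n$ such that the invariants of degree at most $n$ generate $A$;
- $\sigma(G,V)$, the least $n$ such that the homogeneous invariants of degrees $1,\dots,n$ define the null cone.

Clearly $\sigma\le\beta$.

Let $S_d$ be the $SL_2$-module of binary forms of order $d$. The algebra of *covariants* of an $SL_2$-module $V$ is $\mathbb C[V\oplus S_1]^{SL_2}$. The algebra of *combinants* of a pencil of $d$-ics is $\mathbb C[S_d\oplus S_d\oplus S_1]^{SL_2\times SL_2}$, where the second factor changes the basis of the pencil.

Abdesselam and Chipalkatti [AC] gave rational formulae for all linear combinants of a pencil in terms of the first two. They pointed out that polynomial generators for the combinants are known in only a few cases. The same holds for the covariants of one form, where the computations reach $d=10$ [LO]. For general $d$, the basic question since Gordan and Hilbert has been how large the generators can be.

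### Previous results

To my knowledge, the best general bounds are the following.

- **Jordan** [Jo] (see [DKr, KW]). The covariants of any system of binary forms of orders at most $d$ are generated by those of degree at most $d^6$ and order at most $2d^2$.
- **Derksen** [De1], improving on Popov. One has $\beta\le\max\{2,\frac38s\sigma^2\}$. For fixed $G$ and weights of length at most $d$, one has $\sigma=O(d^{\dim G})$. For binary forms this gives $\sigma\le2d^3$.

### New results

**Theorem A.** *If $V$ is any direct sum of modules $S_{d_i}$ with $1\le d_i\le d$, then*
$$\sigma(SL_2,V)\le 40000\,d .$$
*Moreover $\sigma(SL_2,S_d)\ge d-1$ for $d\ge2$, so the order of growth is optimal.*

**Theorem B.** *For every reductive $G$ and every $V$,*
$$\beta(G,V)\le s\,\sigma(G,V).$$
*The $i$-th syzygies of a minimal generating set of $A$ are generated in degree at most $(i+1)s\sigma$. Here $i=1$ corresponds to the relations.*

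**Corollary C.** *The invariants and the covariants of a binary $d$-ic are generated in degree at most $40000\,d^2$, with relations generated in degree at most $80000\,d^2$. The combinants of a pencil of $d$-ics have generators and relations of degree $O(d^2)$.*

**Theorem D.** *Let $G$ be connected reductive, fix a norm on its weights, and put $b=\frac12(\dim G+\operatorname{rank}G)$. There is a constant $C$ such that, for every $d\ge2$ and every $V$ whose weights have length at most $d$,*
$$\beta(G,V)\le C\,(d\log d)^{\dim G},\qquad \sigma(G,V)\le C\,(d\log d)^{b}\log d .$$

The table compares orders of growth in $d$, omitting logarithms in the last three rows. The last row combines Theorems B and D.

| Quantity | Before | Here |
|---|---|---|
| $\sigma$, binary forms | $d^3$ | $d$ (optimal) |
| $\beta$, one binary form | $d^6$ | $d^2$ |
| $\beta$, any number of binary forms | $d^6$ | $d^3$ |
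| $\beta$, fixed connected $G$ | $s\,d^{2\dim G}$ | $d^{\dim G}$ |
| $\beta$, one ternary form | $d^{18}$ | $d^7$ |

I have not optimized the constants. I also do not determine the growth of $\beta(SL_2,S_d)$, which now lies between linear and quadratic.

## 2. The null cone of binary forms

Let $f$ be a form outside the null cone. We show that the covariants of $f$ of a suitable degree $O(d)$ fill more than half of a space carrying a nondegenerate invariant bilinear form. Two of them then pair to a nonzero invariant.

### 2.1. Preliminaries

For $F\in S_m$ and $P\in S_n$, the transvectant $(F,P)_e\in S_{m+n-2e}$ is a nonzero constant times
$$\sum_i(-1)^i\binom ei\,\partial_1^{e-i}\partial_2^iF\cdot\partial_1^i\partial_2^{e-i}P .$$
If we regard forms as polynomials in $x=x_1$ by setting $x_2=1$, Euler's identity gives
$$(F,P)_1\propto mFP'-nF'P,\qquad (F,F)_2\propto mFF''-(m-1)F'^2. \tag{1}$$

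By Hilbert's criterion [Hi], a system $(f_i)\in\bigoplus S_{d_i}$ is in the null cone if and only if there is a point of $\mathbb P^1$ at which every $f_i$ vanishes to order greater than $d_i/2$. The use of quadratic transvectants to detect multiplicities, as in the next lemma, also goes back to Hilbert.

**Lemma 1.** *Let $0\ne F\in S_m$ vanish to order exactly $\nu$ at $p$. For $0\le j\le\min(\nu,m-\nu)$, the form $(F,F)_{2j}$ vanishes at $p$ to order exactly $2(\nu-j)$. In particular:*

1. *if $\nu\le m/2$, then $(F,F)_{2\nu}$ does not vanish at $p$;*
2. *if $\nu\ge m/2$, then $(F,F)_{2(m-\nu)}$ is a nonzero multiple of $\ell^{4\nu-2m}$, where $\ell$ is a linear form vanishing at $p$.*

*Proof.* Take $\ell=x_1$. The term of lowest possible degree in $x_1$ comes only from the transvectant of $x_1^\nu x_2^{m-\nu}$ with itself. Put $(a,b,c)=(j,\nu-j,m-\nu-j)$. Up to a nonzero factor, its coefficient is
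$$\sum_t\frac{(-1)^t}{(a+t)!\,(a-t)!\,(b+t)!\,(b-t)!\,(c+t)!\,(c-t)!}.$$
By Dixon's identity (see [Ab, §3]), this equals
$$\frac{(a+b+c)!}{a!\,b!\,c!\,(a+b)!\,(b+c)!\,(c+a)!}\neq0 .$$
In case 2, the order of vanishing equals the order of the form. ∎

**Lemma 2.** *Let $y\in\mathbb C(\xi)$ have degree $\gamma\ge1$. Let $N\subset\mathbb C(\xi)$ be a $\mathbb C$-subspace whose elements have poles bounded by a fixed effective divisor of degree at most $n$. Then the $\mathbb C(y)$-span of $N$ has dimension*
$$\delta\ge\frac{\gamma\,\dim N}{n+\gamma}.$$

*Proof.* Write $y=Y_1/Y_0$ with coprime binary forms of order $\gamma$. Put $q=\lfloor n/\gamma\rfloor$ and $n_1=q\gamma+\gamma-1\ge n$. Then $N\subset S_{n_1}/\Psi$ for some form $\Psi$ of order $n_1$.

Counting dimensions gives $Y_0S_k+Y_1S_k=S_{k+\gamma}$ for $k\ge\gamma-1$. Therefore
$$N\subset\sum_{e=0}^qy^eB,\qquad B=Y_0^qS_{\gamma-1}/\Psi .$$
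The space $B$ has a basis that is a common multiple of $1,\xi,\dots,\xi^{\gamma-1}$. This is a basis of $\mathbb C(\xi)$ over $\mathbb C(y)$, and the coordinates of elements of $N$ in it are polynomials in $y$ of degree at most $q$.

Projection to some $\delta$ of these coordinates is injective on the span of $N$. Hence $\dim N\le\delta(q+1)\le\delta(n+\gamma)/\gamma$. ∎

### 2.2. Proof of Theorem A for one form

Fix $f\in S_d$ outside the null cone. Let $\mathcal C_{k,m}\subset S_m$ be the space of values at $f$ of the covariants of degree $k$ and order $m$. These spaces are closed under products and transvectants, and degrees add under both operations. If $\mathcal C_{k,m}\ne0$, then $m\le kd$. We must find $k$ with $1\le k\le40000d$ and $\mathcal C_{k,0}\ne0$.

Let $\mu_p\le d/2$ be the order of vanishing of $f$ at $p$. Put
$$\mu=\max_p\mu_p,\qquad w=d-2\mu,\qquad H_j=(f,f)_{2j},\qquad g=H_\mu\in\mathcal C_{2,2w}.$$
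By Lemma 1, we have $H_j\ne0$ for $0\le j\le\mu$, and $H_{\mu_p}(p)\ne0$ for every $p$.

**Step 0: degenerate cases.** If $w=0$, then $g$ is a nonzero invariant. So assume $w>0$.

Suppose that $g$ has a root $p$ of multiplicity at least $w$. Lemma 1 gives $\ell^a\in\mathcal C_{4,a}$, with $\ell(p)=0$ and $a\le4d$. If $a=0$, we are done. Otherwise the resultant of $\ell^a$ and $H_{\mu_p}$ is a nonzero invariant of degree at most $4\cdot2d+2a\le16d$.

From now on, all roots of $g$ have multiplicity $\nu_p<w$. The number $r$ of distinct roots of $g$ then satisfies $3\le r\le2w$.

**Step 1: a pencil with few base points.** Put $t=\lceil10dr/w\rceil$, so that $t\le20d$.

Fix a root $p$ of $g$, and put $j_-=2\mu_p$ and $j_+=2\mu+\nu_p$. For every integer $j\in[j_-,j_+]$ there is a nonzero element $F_j\in\mathcal C_{4,4d-4j}$:

- for $j\le2\mu$, take $H_{\lfloor j/2\rfloor}H_{\lceil j/2\rceil}$;
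- for $j>2\mu$, take $(g,g)_{2(j-2\mu)}$.

By Lemma 1, neither $F_{j_-}$ nor $F_{j_+}$ vanishes at $p$.

Since $j_-\le2\mu\le j_+$, we can write $2\mu t$ as a sum of $t$ integers in $[j_-,j_+]$, at most one of which is not an endpoint. The product of the corresponding $F_j$ is a nonzero element of $\mathcal C_{4t,4tw}$. At most one factor vanishes at $p$, so the product vanishes there to order at most $4d$.

Consequently, a general $Q\in\mathcal C_{4t,4tw}$ vanishes to order at most $4d$ at each of the $r$ roots of $g$. Put
$$y=Q/g^{2t}.$$
Counting poles gives $4tw-4dr\le\deg y\le4tw$. By the choice of $t$, we have $4dr\le0.4\,tw$ and $4tw\le40dr+4w\le42dr$. Thus
$$3.6\,tw\le\deg y\le42\,dr. \tag{2}$$

**Step 2: a rational function built from covariants of bounded degree.** Let $P=(g,g)_2$, which has order $4w-4$. By Lemma 1, it vanishes to order $2\nu_p-2$ at each root $p$ of $g$. So it has $2r-4>0$ further zeros, counted with multiplicity. Put
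$$Z_0=P^3,\qquad Z_1=(g,P)_1^2,\qquad z=Z_1/Z_0 .$$
Both $Z_0$ and $Z_1$ lie in $\mathcal C_{12,12w-12}$.

At a further zero of multiplicity $e$, formula (1) shows that $(g,P)_1$ vanishes to order $e-1$. So $z$ has a pole of order $e+2$ there. Hence $\deg z\ge2r-2$, and
$$r\le\deg z\le12w. \tag{3}$$

**Step 3: generating the field of the symmetry group.** This step uses differential invariants in the manner of the signature curves in [Ol, Ch. 8].

Let $\Gamma\subset PGL_2$ be the stabilizer of the line $\mathbb Cf$, and let $\tilde\Gamma\subset SL_2$ be its preimage. The group $\tilde\Gamma$ acts on $f$ by a character $\chi$, so it acts on $\mathcal C_{k,m}$ by $\chi^k$. A quotient of two elements of the same $\mathcal C_{k,m}$ therefore lies in
$$L=\mathbb C(x)^\Gamma .$$
In particular $y,z\in L$. As $z$ is not constant, $\Gamma$ is finite. Put $h=|\Gamma|$.

Define
$$a=\frac{f'}{d\,f},\qquad u_1=\frac{a'+a^2}{z'^2},\qquad u_2=\frac{z''+2az'}{z'^2}.$$
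We check that $u_1$ and $u_2$ are quotients of covariants of degree $50$.

Let $W=Z_0Z_1'-Z_0'Z_1$, a covariant of degree $24$. Then $z'=W/Z_0^2$. For $F\in S_m$ write $\nabla F=F'-maF$. By (1), we have $f\nabla F\propto(f,F)_1$ and $f^2(a'+a^2)\propto(f,f)_2$. With $U_0=f^2W^2$, direct substitution gives
$$U_0u_1=f^2(a'+a^2)\,Z_0^4,\qquad U_0u_2=fZ_0\,\big(Z_0\cdot f\nabla W-2W\cdot f\nabla Z_0\big).$$
Thus $U_0$, $U_0u_1$ and $U_0u_2$ lie in one space $\mathcal C_{50,m_0}$, with $m_0\le50d$. In particular $u_1,u_2\in L$.

*Claim: $L=\mathbb C(z,u_1,u_2)$.*

Let $n$ be the degree of $\mathbb C(x)$ over $\mathbb C(z,u_1,u_2)$. It suffices to prove $n\le h$. Near a general point there are $n$ distinct local biholomorphisms $\tau$ that preserve $z$, $u_1$ and $u_2$. We show that each belongs to $\Gamma$.

Differentiating $z\circ\tau=z$ twice and using $u_2\circ\tau=u_2$ gives
$$a=\tau'\cdot(a\circ\tau)-\frac{\tau''}{2\tau'}. \tag{4}$$
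It follows that
$$a'+a^2=\tau'^2\cdot\big((a'+a^2)\circ\tau\big)-\frac12\left[\Big(\frac{\tau''}{\tau'}\Big)'-\frac12\Big(\frac{\tau''}{\tau'}\Big)^2\right].$$
Since $u_1\circ\tau=u_1$, the bracket vanishes. The bracket is the Schwarzian derivative of $\tau$, so $\tau$ is a Möbius transformation. Integrating (4) gives $f\propto(f\circ\tau)\,\tau'^{-d/2}$, which says that $\tau\in\Gamma$. This proves the claim.

By the primitive element theorem, $L=\mathbb C(z,u)$ for some $u=u_1+\lambda u_2$ with $\lambda\in\mathbb C$. By Lüroth's theorem, $L=\mathbb C(\xi)$ for some $\xi$.

**Step 4: a large space of covariants.** Put
$$\alpha=[L:\mathbb C(z)]=\frac{\deg z}{h},\qquad\gamma=[L:\mathbb C(y)]=\frac{\deg y}{h}.$$
By (2) and (3), we have $\gamma\le42d\alpha$ and $\alpha,h\le12w$.

Let $J=460d$, and let $N$ be the $\mathbb C$-span of the functions $z^lu^i$ with $0\le l<J$ and $0\le i<\alpha$. Then $\dim N=\alpha J$. On the $\xi$-line, the poles of elements of $N$ are bounded by a divisor of degree at most $\alpha(J+50d)$. By Lemma 2, the $\mathbb C(y)$-span of $N$ has dimension
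$$\delta\ge\frac{\gamma J}{J+50d+42d}=\frac56\,\gamma\ge\frac{3tw}{h}.$$

Let $E$ be the least integer with $tE\ge3100d$. Then $tE\le3120d$. The space $\sum_{e=0}^Ey^eN$ has dimension at least $\delta(E+1)$.

Multiply this space by $Z_0^J\,U_0^\alpha\,g^{2tE+\iota}$, where $0\le\iota<h$. The result lies in a single space $\mathcal C_{k,m}$, with
$$k=12J+50\alpha+4tE+2\iota .$$
Choose $\iota$ so that $2h$ divides $k$. We then have
$$k\le5520d+600d+12480d+24d=18624d,$$
$$m\le12wJ+50d\alpha+4twE+2w\iota\le w\,(6144d+4tE).$$
Since $2tE\ge6200d$ and $h\le12w$, it follows that
$$2h\dim\mathcal C_{k,m}\ \ge\ 6twE\ \ge\ w\,(6200d+4tE)\ >\ m+h. \tag{5}$$

**Step 5: pairing.** As $2h=|\tilde\Gamma|$ divides $k$, the space $\mathcal C_{k,m}$ lies in $M=S_m^{\tilde\Gamma}$.

Fix $0\ne F_0\in M$. The functions $F/F_0$ with $F\in M$ lie in $\mathbb C(\xi)$. The least divisor on the $\xi$-line that bounds their poles pulls back to a divisor contained in $\operatorname{div}F_0$, so its degree is at most $m/h$. Hence $\dim M\le m/h+1$, and (5) gives
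$$\dim\mathcal C_{k,m}>\tfrac12\dim M .$$

The bilinear form $(\,\cdot\,,\cdot\,)_m$ on $S_m$ is nondegenerate and $\tilde\Gamma$-invariant, so its restriction to $M$ is nondegenerate. Therefore it does not vanish identically on $\mathcal C_{k,m}$. This gives $\mathcal C_{2k,0}\ne0$, and $2k<40000d$. ∎

### 2.3. Systems and the lower bound

Let $(f_i)$ be a system outside the null cone. If some $f_i$ is outside its own null cone, §2.2 applies.

Otherwise, by Hilbert's criterion, two nonzero forms $f_i,f_j$ have roots $p_i\ne p_j$ of multiplicities greater than $d_i/2$ and $d_j/2$. Lemma 1 gives quadratic covariants $\ell_i^{a_i}$ and $\ell_j^{a_j}$, where $\ell_i,\ell_j$ are independent linear forms and $0<a_i,a_j\le2d$. Their resultant is a nonzero invariant of degree at most $8d$.

For the lower bound, take $f=x_1^d+x_1x_2^{d-1}$, which has nonzero discriminant. Let $\zeta$ be a primitive $(2d-2)$-th root of unity. The substitution $(x_1,x_2)\mapsto(\zeta x_1,\zeta^{-1}x_2)$ multiplies $f$ by $\zeta^d$. An invariant of degree $k$ can therefore be nonzero at $f$ only if $\zeta^{dk}=1$, which forces $(d-1)\mid k$. This completes the proof of Theorem A. ∎

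## 3. From the null cone to generators

We use two known facts (see [DKe]).

- The ring $A$ is Cohen–Macaulay (Hochster–Roberts [HR]).
- Its Hilbert series has degree at most $0$ as a rational function (Kempf [Ke]).

Together they say that the only nonzero local cohomology module of $A$ with support in $A_+$ is $H=H^s_{A_+}(A)$, and that $H$ vanishes in positive degrees.

The argument below is a standard technique for bounding Castelnuovo–Mumford regularity. We apply it to an overdetermined set of equations for the null cone, so that their degrees never have to be made equal. When the equations already have a common degree, the bound on $\beta$ is known; see for instance [DM]. Syzygy bounds in terms of the degrees of the generators appear in [De2].

**Proof of Theorem B.** Let $\mathbf f$ be a minimal homogeneous generating set of $A$, and let $\mathbf f'$ consist of its elements of degree at most $\sigma$. The set $\mathbf f'$ defines the null cone, so $A/(\mathbf f')$ has finite length. Hence so do all the Koszul homology modules $H_j(\mathbf f';A)$.

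Tensor the Koszul complex of $\mathbf f'$ with a Čech complex computing local cohomology. One spectral sequence of this double complex collapses because the Koszul homology has finite length. The other collapses because $A$ is Cohen–Macaulay. We obtain graded isomorphisms
$$H_j(\mathbf f';A)\cong H_{j+s}(\mathbf f';H).$$
The right side is a subquotient of a sum of modules $H(-e)$, where each $e$ is a sum of $j+s$ degrees of elements of $\mathbf f'$. Therefore
$$H_j(\mathbf f';A)_n=0\qquad\text{for }n>(j+s)\sigma. \tag{6}$$

For $j=0$, this says that every homogeneous invariant of degree greater than $s\sigma$ lies in $(\mathbf f')$. Its degree exceeds $\sigma$, so it lies in $A_+^2$. Thus $\beta\le s\sigma$.

The degrees of the minimal $i$-th syzygies are the degrees occurring in $H_i(\mathbf f;A)$. Adjoin the elements of $\mathbf f\setminus\mathbf f'$ one at a time, using the long exact sequence of Koszul homology. By (6), these degrees are at most
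$$\max_{0\le j\le i}\big((j+s)\sigma+(i-j)\beta\big)\le(i+1)s\sigma .\qquad∎$$

**Remark.** No constant $c<1$ gives $\beta\le c\,s\sigma$ in general. Let $(\mathbb Z/p)^r$ act on $\mathbb C^{r+1}$ with characters $e_1,\dots,e_r,\sum e_i$. Then $s=r+1$ and $\sigma\le p$, while $x_1^{p-1}\cdots x_r^{p-1}x_{r+1}$ is an indecomposable invariant. Let $p,r\to\infty$.

**Proof of Corollary C.** The invariant and covariant algebras of $S_d$ have Krull dimension at most $d$. Apply Theorems A and B to $S_d$ and to $S_d\oplus S_1$.

For combinants, let $d\ge2$, and let $R$ be the invariant ring of the second $SL_2$ factor on $S_d\oplus S_d\oplus S_1$. It is generated by the coordinates of $S_1$ and the Plücker coordinates of $f_1\wedge f_2$. Let $R_0\subset R$ be generated by the coordinates of $S_1$ and the coefficients of the first linear combinant $(f_1,f_2)_1$.

This combinant vanishes only when $f_1\wedge f_2=0$, so $R$ is finite over $R_0$. By reductivity, the algebra of combinants $R^{SL_2}$ is finite over $R_0^{SL_2}$. The latter is the image of the covariant algebra of $S_{2d-2}$ under a map that at most doubles degrees.

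Theorem A now gives $\sigma\le2\cdot40000\,(2d-2)$ for the combinants. Since $s\le2d+4$, Theorem B finishes the proof. ∎

## 4. A bound independent of the dimension

For a torus, degree bounds follow from Steinitz's lemma: a zero-sum sequence of short vectors can be reordered so that all partial sums are short. We prove an analogue for invariant tensors of $G$, with a logarithmic loss.

Let $K\subset G$ be a maximal compact subgroup, with a bi-invariant metric and Haar measure. Put $D=\dim G$, which we may assume positive. All modules are given unitary structures. Constants depend only on $G$ and the metric. We may enlarge $d$, so we assume that $d\ge d_0(G)$ is large.

The *radius* $\rho(W)$ of a module $W$ is the maximal length of its weights. Equivalently, it is the maximal operator norm on $W$ of a unit vector of $\operatorname{Lie}K$. We have
$$\rho(W^*)=\rho(W),\qquad\rho(W\otimes W')\le\rho(W)+\rho(W').$$
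Let $W_{\le R}$ be the sum of the irreducible submodules of $W$ of radius at most $R$.

Given modules $V_1,\dots,V_n$ and a subset $I\subset[n]$, write $V_I=\bigotimes_{i\in I}V_i$. Call an invariant tensor $T\in V_{[n]}$ *$R$-thin at $I$* if
$$T\in(V_I)_{\le R}\otimes V_{I^c}.$$
Because $T$ is invariant, this condition is unchanged when $I$ is replaced by $I^c$.

### 4.1. A balanced cut

The test function in the next proof is modelled on those used in linear programming bounds for packings, such as [CE].

**Lemma 3.** *There are constants $c$ and $n_0$ with the following property. If $n\ge n_0$ and all $\rho(V_i)\le d$, then $V_{[n]}^G$ is spanned by tensors that are $cd$-thin at some $I$ with $n/3\le|I|\le2n/3$.*

*Proof.* Call such sets $I$ balanced. If the conclusion fails, there is an invariant unit vector $T$ whose orthogonal projection to $(V_I)_{\le cd}\otimes V_{I^c}$ is zero for every balanced $I$. We derive a contradiction for suitable $c$ and $n_0$.

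*The test function.* Let $q(g)=\operatorname{dist}(1,g)^2$, and let $\Delta=\operatorname{div}\operatorname{grad}$ on $K$. Near the identity, $q$ is smooth, $|\nabla q|^2=4q$, and $\Delta q$ is bounded. Put
$$v=\max(0,1-d^2q),\qquad u=v^3 .$$
Then $u$ is a $C^2$ class function with $u(g^{-1})=u(g)$. For a constant $c_1>0$,
$$\Delta u=d^2v\,\big(24(1-v)-3v\,\Delta q\big)\ge d^2v\,(24-c_1v)\ge-\kappa u,\qquad\kappa=\frac{c_1^2d^2}{96}.$$
The last inequality follows from $24(1-c_1v/48)^2\ge0$. Define the convolution
$$\varphi=(\Delta u+2\kappa u)*u\ \ge\ \kappa\,u*u\ \ge\ 0 .$$
It is supported in the ball of radius $2/d$.

On an irreducible module $W$, the operator $\int u(g)g\,dg$ is a real scalar $\hat u(W)$ with $|\hat u(W)|\le\int u=O(d^{-D})$. The operator $\int\varphi(g)g\,dg$ is the scalar
$$(2\kappa-\Omega_W)\,\hat u(W)^2,$$
where $\Omega_W\ge\rho(W)^2$ is the Casimir eigenvalue. Define $c$ by $cd=\sqrt{2\kappa}$. The scalar is always at most $c_2\kappa d^{-2D}$, and it is at most $0$ when $\rho(W)>cd$.

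Let $g_I$ act as $g$ on the factors in $I$ and as the identity on the others. Consider
$$\Sigma=2^{-n}\sum_{I\subset[n]}\int\varphi(g)\,\langle g_IT,T\rangle\,dg .$$

*Upper bound.* Each balanced $I$ contributes at most $0$. By Hoeffding's inequality, the proportion of unbalanced sets is at most $2e^{-n/18}$. Hence
$$\Sigma\le2c_2\,\kappa d^{-2D}e^{-n/18}.$$

*Lower bound.* Write $g$ in the support of $\varphi$ as $\exp X$, with $|X|\le2/d$. Let $X$ act on $V_j$ as $\sqrt{-1}\,X_j$, so that $X_j$ is Hermitian and $\|X_j\|\le d|X|\le2$. On $V_j$ we have
$$\frac{1+g}{2}=\cos(X_j/2)\,\exp(X/2).$$
Since $\exp(X/2)$ fixes $T$,
$$2^{-n}\sum_I\langle g_IT,T\rangle=\Big\langle\Big(\bigotimes_j\cos(X_j/2)\Big)T,\ T\Big\rangle\ \ge\ \cos(d|X|/2)^n\ \ge\ 0 .$$

Suppose $n\ge16$, and restrict the integral to the ball $|X|\le1/(d\sqrt n)$. On this ball the last expression is at least $1/2$. Also $u*u$ is at least a constant times $d^{-D}$ there, because $u\ge(3/4)^3$ on the ball of radius $1/(2d)$. Therefore
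$$\Sigma\ge c_3\,\kappa d^{-2D}n^{-D/2}$$
with $c_3>0$. This contradicts the upper bound once $n\ge n_0$, where $n_0$ does not depend on $d$. ∎

### 4.2. Reordering

Say that an invariant tensor has *width at most $R$* if, for some ordering of the factors, it is $R$-thin at every initial segment.

**Proposition 4.** *If all $\rho(V_i)\le d$, then $V_{[n]}^G$ is spanned by tensors of width at most $C_1d\log(2n)$.*

*Proof.* We first show that there is a constant $e$ such that every irreducible $W$ with $\rho(W)\le cd$ is a summand of some
$$\mathcal E=E_1\otimes\dots\otimes E_e,\qquad\rho(E_i)\le d .$$
The dominant weights are the lattice points of a rational polyhedral cone. Fix finitely many lattice vectors generating this cone. Write the highest weight of $W$ as a nonnegative combination of linearly independent generators, and take integer parts of the coefficients. This expresses it as a sum of $O(d)$ dominant weights from a fixed finite set. So $W$ is a summand of a tensor product of $O(d)$ modules of bounded radius. These can be grouped into a bounded number of products of radius at most $d$.

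Now let $n$ be large enough that $n\ge n_0$ and $2n/3+e\le3n/4$. By Lemma 3, it suffices to treat an invariant tensor
$$T\in W\otimes V_{I^c},$$
where $I$ is balanced and $W\subset V_I$ is irreducible of radius at most $cd$. Since $W$ is a summand of $\mathcal E$, the tensor $T$ is the contraction along $\mathcal E$ of two invariant tensors
$$T_1\in V_I\otimes\mathcal E^*,\qquad T_2\in\mathcal E\otimes V_{I^c}.$$
Each has at most $3n/4$ factors, all of radius at most $d$.

Suppose that $T_1$ and $T_2$ have width at most $R$. We claim that their contraction has width at most $R+ed$. Concatenate their two orderings and delete the auxiliary factors.

Let $P\subset I$ be an initial segment. Then $T_1$ is $R$-thin at the union of $P$ with some auxiliary factors, whose product $\mathcal E'$ has radius at most $ed$. If $U$ and $U'$ are irreducible and $U'\subset U\otimes\mathcal E'$, then $U$ occurs in $U'\otimes\mathcal E'^*$. Hence
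$$(V_P\otimes\mathcal E')_{\le R}\subset(V_P)_{\le R+ed}\otimes\mathcal E'.$$
So $T_1$ is $(R+ed)$-thin at $P$. Contraction does not touch the factors in $P$, so it preserves this property.

Every other initial segment has as its complement a final segment of $I^c$, and the same argument applies there to $T_2$. This proves the claim.

Contraction is bilinear. So if width $R$ suffices for all lists of at most $3n/4$ factors, then width $R+ed$ suffices for $n$ factors. For bounded $n$, width $nd$ suffices. Induction finishes the proof. ∎

### 4.3. Proof of Theorem D

We use two published theorems.

- **Razmyslov** [Ra]. In an associative $\mathbb C$-algebra satisfying the identity $x^N=0$, every product of $N^2$ elements is zero.
- **Shitov** [Sh]. The algebra generated by a set of $N\times N$ matrices is spanned by the words of length at most $2N\log_2N+4N$.

Every invariant of degree $n$ has the form $T(v,\dots,v)$ with $T\in((V^*)^{\otimes n})^G$. Permuting the factors of $T$ does not change this polynomial. By Proposition 4, the invariants of degree $n$ are spanned by those for which $T$ is $R$-thin at every set $\{1,\dots,i\}$, where
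$$R=C_1d\log(2n).$$

Decompose $(V^*)^{\otimes n}$ one factor at a time. Start with $W_0=\mathbb C$, and split each $W_{i-1}\otimes V^*$ into irreducible summands $W_i$. The chains ending in a trivial module $W_n$ index a basis of the invariant tensors. The basis vector of a chain is $W_i$-isotypic in the first $i$ factors, for each $i$. So the expansion of $T$ involves only chains with all $\rho(W_i)\le R$.

An inclusion $W_i\subset W_{i-1}\otimes V^*$ is an equivariant linear map $M_i:V\to\operatorname{Hom}(W_i,W_{i-1})$. We conclude that the invariants of degree $n$ are spanned by products
$$F(v)=M_1(v)M_2(v)\cdots M_n(v),\qquad W_0=W_n=\mathbb C,\quad\rho(W_i)\le R. \tag{7}$$

**The bound on $\beta$.** Let $W$ be irreducible of dimension $N$. Let $\mathcal M$ be the algebra of equivariant polynomial maps $V\to\operatorname{End}W$, and let $\mathcal M_+$ be its part of positive degree. By the Cayley–Hamilton theorem, $\mathcal M_+/A_+\mathcal M$ satisfies $x^N=0$. By Razmyslov's theorem, every product of $N^2$ elements of $\mathcal M_+$ lies in $A_+\mathcal M$.

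Suppose that $W$ occurs more than $N^2$ times among $W_1,\dots,W_n$ in (7). Then $F$ contains such a product, preceded by a factor of positive degree. So $F\in A_+^2$.

Take $n=\beta$. Some product (7) lies outside $A_+^2$, and so
$$\beta\le\sum_{\rho(W)\le R}(\dim W)^2, \tag{8}$$
where the sum runs over isomorphism classes of irreducible modules. This is the analogue of Noether's bound $\beta\le|G|=\sum(\dim W)^2$ for finite groups.

There are $O(R^{\operatorname{rank}G})$ terms in (8). By Weyl's dimension formula, each has $\dim W=O(R^{(D-\operatorname{rank}G)/2})$. Thus
$$\beta=O\big((d\log2\beta)^D\big).$$
This forces $\log\beta=O(\log d)$, and hence $\beta=O((d\log d)^D)$.

**The bound on $\sigma$.** Let $v$ be outside the null cone. Some product (7) of degree $n\le\beta$ is nonzero at $v$, and for such $n$ we have $R=O(d\log d)$.

Regard the $M_i(v)$ as endomorphisms of $\bigoplus_{\rho(W)\le R}W$, a space of dimension $N=O(R^b)$. Their product has nonzero trace. Apply Shitov's theorem to $M_2(v)\cdots M_n(v)$. It follows that some nonempty word in the $M_i(v)$, of length at most $2N\log_2N+4N+1$, has nonzero trace.

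This trace is the value at $v$ of a homogeneous invariant whose degree is the length of the word. Hence $\sigma=O((d\log d)^b\log d)$. ∎

**Remark.** For tori, Theorem D is sharp up to logarithms. The weights $e_1,\ e_2-de_1,\ \dots,\ e_r-de_{r-1},\ -de_r$ give an invariant ring generated by one monomial of degree $1+d+\dots+d^r$.

## References

[Ab] A. Abdesselam, *An algebraic independence result related to a conjecture of Dixmier on binary form invariants*, arXiv:1903.11147.

[AC] A. Abdesselam and J. Chipalkatti, *On the linear combinants of a binary pencil*, Glasgow Math. J. 51 (2009).

[CE] H. Cohn and N. Elkies, *New upper bounds on sphere packings I*, Ann. of Math. 157 (2003).

[De1] H. Derksen, *Polynomial bounds for rings of invariants*, Proc. Amer. Math. Soc. 129 (2001), 955–963.

[De2] H. Derksen, *Degree bounds for syzygies of invariants*, Adv. Math. 185 (2004).

[DKe] H. Derksen and G. Kemper, *Computational Invariant Theory*, 2nd ed., Springer, 2015.

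[DKr] H. Derksen and H. Kraft, *Constructive invariant theory*, Séminaires et Congrès 2 (1997), 221–244.

[DM] H. Derksen and V. Makam, *Polynomial degree bounds for matrix semi-invariants*, Adv. Math. 310 (2017).

[Hi] D. Hilbert, *Über die vollen Invariantensysteme*, Math. Ann. 42 (1893).

[HR] M. Hochster and J. Roberts, *Rings of invariants of reductive groups acting on regular rings are Cohen–Macaulay*, Adv. Math. 13 (1974).

[Jo] C. Jordan, *Mémoire sur les covariants des formes binaires*, J. Math. Pures Appl. (3) 2 (1876); second memoir, ibid. 5 (1879).

[Ke] G. Kempf, *The Hochster–Roberts theorem of invariant theory*, Michigan Math. J. 26 (1979).

[KW] H. Kraft and J. Weyman, *Degree bounds for invariants and covariants of binary forms*, preprint, 1999.

[LO] R. Lercier and M. Olive, *Covariant algebra of the binary nonic and the binary decimic*, arXiv:1509.08749.

[Ol] P. Olver, *Classical Invariant Theory*, Cambridge University Press, 1999.

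[Ra] Yu. Razmyslov, *Trace identities of full matrix algebras over a field of characteristic zero*, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

[Sh] Y. Shitov, *An improved bound for the lengths of matrix algebras*, Algebra Number Theory 13 (2019); arXiv:1807.09310.
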